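\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}
\title[Hypersurfaces of spheres are algebraic links]{Every separating hypersurface of a sphere is the link of a real polynomial singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a compact submanifold $A\subset S^{n-1}$ of codimension zero, we construct a polynomial $f:\R^n\to\R$ with an isolated critical point at the origin such that, on all small spheres, the set $\{f\le 0\}$ is isotopic to $A$. This solves the realization problem for real Milnor fibrations of functions in every dimension, and supplies the hypersurface case missing from Akbulut and King's theorem on algebraic knots. We deduce a topological characterization of the real algebraic hypersurfaces of $\R^n$ with isolated singularities, compact or not. We also deduce that on a closed manifold a polynomial function needs no more critical points than a smooth function with cone-like critical points. Finally, we solve the realization problem for maps $\R^8\to\R^5$.
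\end{abstract}

\maketitle

\section{Introduction}

Milnor showed in \cite[Section 11]{Mi} that a polynomial map $F:(\R^n,0)\to(\R^p,0)$ with an isolated critical point induces, on each small sphere, an open book structure with base $S^{p-1}$ and binding the link of $F^{-1}(0)$. For a function $f$ the base has two points. The open book is then the decomposition of the sphere into the pages $\{f\le 0\}$ and $\{f\ge 0\}$, which are diffeomorphic to the two Milnor fibers. The \emph{realization problem} asks which open books arise from polynomials.

\vspace{0.2cm}

A smooth or semi-algebraic model can always be obtained by taking a cone. The difficulty with polynomials is one of parity: an initial form repeats near $-x$, up to sign, whatever it does near $x$. Looijenga \cite{Lo} realized the open books that are symmetric under the antipodal map, and hence the connected sum of any open book with a suitably oriented copy of itself. This doubling is behind the examples of \cite{CL, AHSS}. For $(n,p)=(4,2)$, see \cite{Pe, BS, Bo}.

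\vspace{0.2cm}

Akbulut and King \cite{AK1} removed the second copy, at the price of controlling only the zero set. They proved that $\partial U$ is the link of a weakly isolated singularity whenever $U\subset S^{n-1}$ is a compact submanifold with trivial normal bundle and \emph{positive codimension}. This covers links of codimension at least two. It leaves out hypersurfaces, for which the zero set and the signs of $f$ make up the whole open book. King \cite{K} had classified isolated critical points by data of this kind, but to our knowledge it was not known which data come from polynomial functions.

\vspace{0.2cm}

For $p\ge 2$, Dutertre, Ara\'ujo dos Santos, Chen and Andrade \cite{DACA} studied the open books defined by $F/\|F\|$ on semi-algebraic manifolds. They found that the two pages of each component $f_j$ have the homotopy type of the page of $F$, and that the Euler characteristics of all the links are determined by that page and the ambient manifold. So the components of such maps are very special functions.

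\vspace{0.2cm}

In this paper we prove that for a single function there is no restriction at all (Theorem \ref{t:main}): every decomposition of $S^{n-1}$ into two pages is realized, up to isotopy. From Akbulut and King \cite{AK1, AK2} we take the idea of thickening an arrangement of spheres on one side of a hyperplane only. The thickened arrangement is the desired page with some balls removed. The new step gets rid of these cavities inside the sphere, by puncturing their walls along a tree.

The theorem has two global consequences. First, every hypersurface of $\R^n$ with conic singularities and conic ends is ambiently homeomorphic to an algebraic one (Theorem \ref{t:global}). This is an embedded version, in codimension one, of the main result of \cite{AK2}, and it extends Seifert's theorem \cite{Se} beyond compact smooth hypersurfaces. Second, Funar \cite{F2} asked whether the least number of critical points is the same for analytic maps as for smooth maps with cone-like singularities. We answer the corresponding question for real valued functions (Theorem \ref{t:crit} and Corollary \ref{c:cone}).

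In another direction, we combine Looijenga's argument with a theorem of Tang and Zhang \cite{TZ} to classify the polynomial open books for $(n,p)=(8,5)$. All smooth ones occur, and there are infinitely many (Theorem \ref{t:85}). We do not solve the realization problem for general $p\ge 2$.

\vspace{0.3cm}

The paper is organized as follows. Section 2 proves the realization theorem. Section 3 explains how to insert the resulting singularities in a function on a manifold. Section 4 treats open books on $S^7$. Section 5 gives examples and the application to algebraic hypersurfaces.

\section{Realization theorem}

\subsection{Statement}

A \emph{region} of a manifold is a compact smooth submanifold of codimension zero, with boundary. The region or its boundary may be empty. Two sets are \emph{isotopic} if a compactly supported smooth ambient isotopy carries one onto the other. We use two standard facts.

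\begin{itemize}
\item[(I1)] Let $g_s$, $s\in[0,1]$, be a smooth family of functions having $0$ as a regular value. If the sets $\{g_s\le 0\}$ lie in a fixed compact set, they are isotopic.
\item[(I2)] The isotopy class of a closed codimension zero submanifold $Y$ with compact boundary does not change if we add a product cobordism along $\partial Y$. Nor does it change if we add a ball disjoint from $Y$ together with a $1$-handle joining that ball to $Y$.
\end{itemize}

\begin{theorem}\label{t:main}
Let $n\ge 2$ and let $A$ be a region of $S^{n-1}$. There is a polynomial $f:(\R^n,0)\to(\R,0)$ with an isolated critical point at the origin such that, for all small $r>0$, the function $\omega\mapsto f(r\omega)$ on $S^{n-1}$ has $0$ as a regular value and
$$A_r=\{\omega\in S^{n-1} \mid f(r\omega)\le 0\}$$
is isotopic to $A$.
\end{theorem}

If $A$ is empty or is the whole sphere, take $f=\pm\|x\|^2$. If $n=2$ and $A$ consists of $k\ge1$ arcs, take $f=|z|^2\operatorname{Re} z^k$ on $\mathbb C=\R^2$. We may therefore assume that $m=n-1\ge 2$ and $\partial A\neq\emptyset$. After an isotopy, $A$ lies in the open upper hemisphere. We identify this hemisphere with $\R^m$ by
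\begin{equation}\label{eq:chart}
\omega=\frac{(y,1)}{\sqrt{1+\|y\|^2}},\qquad y\in\R^m.
\end{equation}

\subsection{Cutting a region into balls}

The next statement is a variant of the spines of \cite{AK1, AK2}. We give a direct proof.

\begin{proposition}\label{p:cut}
Let $A\subset\R^m$ be a nonempty region. There are finitely many polynomials $a_v$, $v\in V$, whose leading forms are powers of $\|y\|^2$ up to positive factors, with the following properties. Put
$$a=\prod_{v\in V}a_v,\qquad d=\deg a,\qquad Z=a^{-1}(0),\qquad u=\frac{a^2}{(1+\|y\|^2)^{d}}.$$
\begin{enumerate}
\item At each point of $Z$, the $a_v$ that vanish have independent gradients.
\item $\R^m\setminus Z$ is a disjoint union of open sets $\Omega,C_1,\dots,C_k$ such that, for all small $\delta>0$:
\begin{itemize}
\item[(i)] each set $C_i\cap\{u\ge\delta\}$ is a smooth closed ball;
\item[(ii)] the closure of the complement of $\Omega\cap\{u\ge\delta\}$ is a region isotopic to $A$.
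\end{itemize}
\end{enumerate}
\end{proposition}

Note that $u$ has a positive limit at infinity. Hence the sets $\{u\le\delta\}$ are compact for small $\delta$, and they shrink to $Z$ as $\delta\to0$.

\begin{proof}
Write $A=\{q\le 0\}$, where $q$ is smooth, has $0$ as a regular value and equals $1$ outside a compact set. Take the standard periodic triangulation of a fine cubical lattice, translated so that $q$ vanishes at no vertex. Let $\varphi_v$ be the barycentric coordinate of the vertex $v$, extended by zero. As the mesh tends to $0$, the function $\sum q(v)\varphi_v$ tends uniformly to $q$, together with its gradient. We fix the mesh so small that all sufficiently fine mollifications $\tilde q$ of this function are $C^1$-close to $q$. Then $\{\tilde q\le0\}$ is isotopic to $A$ by (I1). Let $V$ be the finite set of vertices where $q<0$, and put $\varepsilon=1/(8(m+1))$.

On the open star $\{\varphi_w>0\}$ of a vertex $w$, every $\varphi_v$ is affine along the segments issuing from $w$. So $(y-w)\cdot\nabla\varphi_v=\varphi_v(y)-\varphi_v(w)$ almost everywhere on that star. The gradients $\nabla\varphi_v$ are bounded. Therefore, given $\eta>0$, convolution with one sufficiently concentrated kernel gives smooth functions $\tilde\varphi_v\ge0$ with $\sum\tilde\varphi_v=1$ and
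\begin{equation}\label{eq:euler}
\begin{aligned}
&|\tilde\varphi_v-\varphi_v|<\eta &&\text{everywhere},\\
&|(y-w)\cdot\nabla\tilde\varphi_v(y)-\varphi_v(y)+\varphi_v(w)|<\eta &&\text{if } \varphi_w(y)\ge\varepsilon/2 .
\end{aligned}
\end{equation}
We take $\eta$ small. Only a bounded number of the $\tilde\varphi_v$ are nonzero near any point, so the constants in the terms $O(\eta)$ below do not depend on $\eta$.

\vspace{0.2cm}
\noindent\emph{Step 1: a standard form for $A$.} Put $\sigma=\sum_{v\in V}\tilde\varphi_v$ and
$$g_s=\sum_v c_v(s)\tilde\varphi_v,\qquad c_v(s)=(1-s)q(v)+s\operatorname{sign}q(v).$$
The numbers $|c_v(s)|$ lie between two positive constants. If $g_s(y)=0$, choose $w$ with $\varphi_w(y)\ge 1/(m+1)$. By \eqref{eq:euler},
$$(y-w)\cdot\nabla g_s(y)=-c_w(s)+O(\eta)\ne0 .$$
Since $g_0=\tilde q$ and $g_1=1-2\sigma$, (I1) shows that $A$ is isotopic to the region $\{\sigma\ge 1/2\}$.

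\vspace{0.2cm}
\noindent\emph{Step 2: the polynomials.} Let $B_R$ be a closed ball centered at $0$ whose interior contains the supports of the $\tilde\varphi_v$, $v\in V$. Following Seifert \cite{Se}, approximate $\varepsilon-\tilde\varphi_v$ by a polynomial in the $C^1$ topology on $B_{3R}$, and add $(\|y\|/2R)^{2N}$ with $N$ large. The resulting polynomial $a_v$ has the required leading form. It is $C^1$-close to $\varepsilon-\tilde\varphi_v$ on $B_R$ and is at least $\varepsilon/2$ outside $B_R$. By Sard's theorem, (1) holds after adding small positive constants to the $a_v$. We may assume that \eqref{eq:euler} holds on $B_R$ with $\varepsilon-a_v$ in place of $\tilde\varphi_v$.

For $y\notin Z$, let $\tau(y)=\{v\in V\mid a_v(y)<0\}$. If $v\in\tau(y)$, then $\varphi_v(y)>\varepsilon-\eta>0$. So $\tau(y)$ is either empty or the vertex set of a simplex. Let $\Omega$ be the set where $\tau(y)=\emptyset$. For each simplex $\tau$ with vertices in $V$, let $C_\tau$ be the set where $\tau(y)=\tau$. It is bounded and contains the barycenter $b_\tau$. These sets are the $C_i$.

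Let $C$ be $\Omega$ or one of the $C_\tau$. Say that a vector field $\xi$ \emph{points out of} $C$ if, at each point of $\overline C$ where some $a_v$ vanishes, $\xi a_v$ is nonzero and has the sign opposite to that of $a_v$ on $C$. In that case
$$\xi\log u=2\sum_v\frac{\xi a_v}{a_v}+O(1)$$
tends to $-\infty$ along every sequence in $C$ converging to a point of $Z$. By compactness,
\begin{equation}\label{eq:out}
\xi u<0\quad\text{on } C\cap\{u\le\delta\},\quad\text{for all small }\delta .
\end{equation}

\vspace{0.2cm}
\noindent\emph{Step 3: proof of {\rm(i)}.} The field $\xi=y-b_\tau$ is the average of the fields $y-w$, $w\in\tau$. On $\overline{C_\tau}$ we have $\varphi_w\ge\varepsilon/2$ for all $w\in\tau$. At a point of $\overline{C_\tau}$ where $a_v=0$, \eqref{eq:euler} therefore gives
$$\xi a_v=\varphi_v(b_\tau)-\varepsilon+O(\eta).$$
This is positive if $v\in\tau$, since then $\varphi_v(b_\tau)\ge8\varepsilon$. It is negative if $v\notin\tau$, since then $\varphi_v(b_\tau)=0$. Thus $\xi$ points out of $C_\tau$.

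By \eqref{eq:out}, the compact set $C_\tau\cap\{u\ge\delta\}$ has smooth boundary, and $\xi$ points strictly outwards along it. For small $\delta$ the set contains $b_\tau$ in its interior. Hence every ray from $b_\tau$ meets the boundary exactly once, and transversally. So the set is a ball.

\vspace{0.2cm}
\noindent\emph{Step 4: proof of {\rm(ii)}.} Put $X=\Omega\cap\{u\ge\delta\}$. On $\overline\Omega$ we have $\sigma\le(m+1)\varepsilon+O(\eta)<1/2$. The set
$$\Theta=\{\sigma\le1/2\}\setminus\Int X$$
is compact, and it lies in $B_R$ for small $\delta$.

At each point of $\{\sigma\le1/2\}$, some vertex $w\notin V$ has $\varphi_w>\varepsilon$. A partition of unity thus gives a field $\xi=\sum_{w\notin V}\chi_w(y)\,(y-w)$ on $\{\sigma\le1/2\}\cap B_R$, with $\chi_w$ supported in $\{\varphi_w>\varepsilon/2\}$. By \eqref{eq:euler},
$$\xi\sigma=\sigma+O(\eta),\qquad \xi a_v=-\varphi_v+O(\eta)\quad(v\in V).$$
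The second formula shows that $\xi$ points out of $\Omega$. By \eqref{eq:out}, $\xi$ enters $\Theta$ transversally along $\partial X$. If $\delta$ is small, then at each point of $\Theta$ some $a_v$ is less than $\varepsilon/4$. Hence $\sigma\ge\varepsilon/2$ and $\xi\sigma>0$ on $\Theta$.

It follows that every trajectory of $\xi$ in $\Theta$ runs from $\partial X$ to $\{\sigma=1/2\}$, so $\Theta$ is a product cobordism. The closure of the complement of $X$ is $\{\sigma\ge1/2\}\cup\Theta$. It is isotopic to $A$ by (I2) and Step 1.
\end{proof}

\subsection{The polynomial}

We keep the notation of Proposition \ref{p:cut}. Consider the graph with vertices $\Omega,C_1,\dots,C_k$, in which two vertices are adjacent if they lie on the two sides of $Z$ at some point where exactly one $a_v$ vanishes. This graph is connected. Indeed, by Proposition \ref{p:cut}(1), a generic path in $\R^m$ meets $Z$ only at such points, and transversally.

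Choose a spanning tree with root $\Omega$, and number the $C_i$ so that the parent of $C_i$ is $\Omega$ or some $C_j$ with $j<i$. For each $i$, choose a point $c_i\in Z$ at which $C_i$ is adjacent to its parent.

Write $x=(x',x_n)\in\R^m\times\R$. Choose $j\ge 0$ such that $e=d+2j\ge k$, and put
$$P(x)=\|x\|^{2j}\,x_n^{d}\,a(x'/x_n),\qquad B(x)=\|x\|^{2(e-k)}\prod_{i=1}^k\|x'-x_nc_i\|^2 .$$
These are homogeneous polynomials of degrees $e$ and $2e$. We shall prove Theorem \ref{t:main} for
\begin{equation}\label{eq:f}
f=P^2-x_nB+\|x\|^{2e+2}.
\end{equation}

For $\omega\in S^m$ we have
$$f(r\omega)=r^{2e}\bigl(P(\omega)^2-r\,\omega_nB(\omega)+r^2\bigr).$$
This is positive on the closed lower hemisphere. In the chart \eqref{eq:chart} of the upper hemisphere, it equals $r^{2e}(Q_r+r^2)$, where
$$Q_r=u-r\beta,\qquad \beta(y)=\frac{\prod_i\|y-c_i\|^2}{(1+\|y\|^2)^{k+1/2}} .$$
Thus $A_r=\{Q_r\le-r^2\}$. The function $\beta$ is bounded and nonnegative. It vanishes only at the $c_i$, where it has nondegenerate minima.

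We need two elementary estimates. First, Proposition \ref{p:cut}(1) gives
\begin{equation}\label{eq:log}
\|\nabla u\|/u\to\infty\quad\text{as } u\to0,\ u>0 .
\end{equation}
Second, each $c_i$ has a small neighborhood $U_i$ with coordinates $(z,z')\in\R\times\R^{m-1}$, centered at $c_i$, in which $u=z^2$. For some constant $L$ we have on $U_i$
\begin{equation}\label{eq:local}
\begin{gathered}
|\partial_z\beta|\le L\sqrt\beta,\qquad |\partial_z\beta|\le L(|z|+\|z'\|),\\
\partial_{z'}\beta=0\ \Longrightarrow\ \|z'\|\le L|z| .
\end{gathered}
\end{equation}
On a compact neighborhood of $Z$ with the $U_i$ removed, $\beta$ is bounded below by a constant $\beta_0\in(0,1)$.

\begin{lemma}\label{l:thick}
For small $r$, the set $\{Q_r\ge r^2\}$ is a disjoint union $X\sqcup D_1\sqcup\dots\sqcup D_k$. Here $D_i\subset C_i$ is a ball, $X\subset\Omega$, and the closure of the complement of $X$ is a region isotopic to $A$.
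\end{lemma}

\begin{proof}
For $s\in[0,1]$, put $\beta_s=(1-s)(\beta+r)+s>0$ and $g_s=u-r\beta_s$. Then $g_0=Q_r-r^2$ and $g_1=u-r$. At a zero of $g_s$ we have $0<u=r\beta_s=O(r)$, so the point is close to $Z$.

If the point is outside the $U_i$, then $u\ge r\beta_0$. By \eqref{eq:log}, $\|\nabla u\|>r\|\nabla\beta_s\|$ for small $r$. If it is in some $U_i$, then by \eqref{eq:local}
$$|\partial_zu|=2\sqrt{r\beta_s}>rL\sqrt{\beta_s}\ge r|\partial_z\beta_s| .$$
So $0$ is a regular value of every $g_s$.

Since $g_s<0$ on $Z$, the parts of $\{g_s\ge0\}$ lying in $\Omega,C_1,\dots,C_k$ each vary by an isotopy. For $s=1$ they are described by Proposition \ref{p:cut}(2).
\end{proof}

\begin{lemma}\label{l:holes}
For small $r$, the only critical points of $Q_r$ in $\{|Q_r|\le r^2\}$ are the $c_i$. They are nondegenerate of index $m-1$, with critical value $0$.
\end{lemma}

\begin{proof}
On the compact set $\{|Q_r|\le r^2\}$ we have $u=O(r)$. Outside the $U_i$ we also have $u\ge r\beta_0-r^2$, so $\nabla Q_r\neq0$ there by \eqref{eq:log}.

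A critical point in $U_i$ satisfies $\partial_{z'}\beta=0$ and $2z=r\partial_z\beta$. By \eqref{eq:local}, $2|z|\le rL(1+L)|z|$. Hence $z=0$, and then $z'=0$.

The Hessian of $Q_r$ at $c_i$ is $2\,dz^2-r\operatorname{Hess}\beta$. It is negative definite on the hyperplane $z=0$ and positive on the $z$-axis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Morse theory to $-Q_r$ on $\{|Q_r|\le r^2\}$. By Lemma \ref{l:holes}, the set $\{Q_r\ge-r^2\}$ is obtained from $\{Q_r\ge r^2\}$ by attaching disjoint $1$-handles $H_1,\dots,H_k$ and then a product cobordism.

The core of $H_i$ passes through $c_i$. It is transverse to $Z$ there, because the Hessian is negative definite on $T_{c_i}Z$. On the rest of the core $Q_r>0$, whereas $Q_r\le0$ on $Z$. So one half of the core lies in $C_i$ and the other half lies in the parent of $C_i$. In the notation of Lemma \ref{l:thick}, $H_i$ therefore joins $D_i$ to $X$ or to some $D_j$ with $j<i$.

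Put $Y_0=X$ and $Y_i=Y_{i-1}\cup H_i\cup D_i$. The ball $D_i$ is disjoint from $Y_{i-1}$, so $Y_i$ is isotopic to $Y_{i-1}$ by (I2). Hence $\{Q_r\ge-r^2\}$ is isotopic to $X$. Taking closures of complements, $A_r$ is isotopic to $A$. The isotopy has compact support in $\R^m$, so it extends to the sphere.

By Lemma \ref{l:holes}, $-r^2$ is a regular value of $Q_r$. So $0$ is a regular value of $f$ on every small sphere. A polynomial has finitely many critical values, so all critical points of $f$ near the origin lie in $f^{-1}(0)$. The origin is therefore an isolated critical point.
\end{proof}

\section{Milnor balls and critical points}

In this section we use Theorem \ref{t:main} to modify a function inside a ball without changing the ambient manifold. For this it matters that the theorem gives an isotopy, and not only a diffeomorphism of pairs.

Let $N$ be a smoothly embedded closed $n$-ball in an $n$-manifold, $n\ge2$. Let $h$ be a smooth function defined near $\partial N$. We call $N$ a \emph{Milnor ball} for $h$ at the level $c$ if:
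\begin{itemize}
\item[(a)] $c$ is a regular value of $h_{|\partial N}$;
\item[(b)] at each critical point of $h_{|\partial N}$, the outward derivative of $h$ is nonzero and has the sign of $h-c$.
\end{itemize}
Both conditions are open. By the Curve Selection Lemma, all small round balls centered at an isolated critical point of an analytic function are Milnor balls. Conditions of type (b) also appear in \cite[Section 3]{DACA}.

\subsection{Filling a ball}

\begin{lemma}\label{l:fill}
Let $N$ be the unit ball of $\R^n$, and let $h$ satisfy Condition {\rm(a)} with $c=0$. There is a smooth function $h'$ on $N$ such that:
\begin{enumerate}
\item $h'=h$ near $\partial N$;
\item near the origin, $h'$ is a polynomial with $h'(0)=0$ and an isolated critical point at $0$;
\item $0$ is a regular value of $h'$ on each sphere $\|x\|=s$, $0<s\le1$.
\end{enumerate}
If Condition {\rm(b)} also holds, $h'$ can be chosen with no critical point other than the origin.
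\end{lemma}

\begin{proof}
Apply Theorem \ref{t:main} to $A=\partial N\cap\{h\le0\}$. After a dilation, we may assume that its conclusion holds for all $r\le1$ and that all the balls $\|x\|\le r$, $r\le1$, are Milnor balls for $f$.

There is a smooth family of regions $A^s\subset S^{n-1}$, $0<s\le 1$, equal to $\{f(s\omega)\le0\}$ for $s\le 2/3$ and to $\{h(s\omega)\le0\}$ for $s$ near $1$. Convex combinations of regular defining functions of a region are again regular defining functions. So a partition of unity gives a function $g$ that satisfies (1)--(3) and equals $f$ for $\|x\|\le1/2$. This proves the first statement.

Now assume (b). Let $\Lambda$ be the compact set of points with $s=\|x\|\ge1/4$ at which the restriction of $g$ to the sphere of radius $s$ is critical. By (3), $g\ne0$ on $\Lambda$. The function $\partial_sg/g$ is bounded on $\Lambda$. It is positive there when $s\le1/2$ and when $s$ is near $1$.

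Choose a smooth positive nondecreasing function $\mu(s)$, constant for $s\le1/4$ and equal to $1$ near $s=1$. We can make $\mu'/\mu$ as large as we like on any given compact subinterval of $(1/4,1)$. So we can arrange that
$$\frac{\partial_sg}{g}+\frac{\mu'}{\mu}>0\quad\text{on }\Lambda .$$
Then $h'=\mu(\|x\|)\,g$ has no critical point other than the origin.
\end{proof}

\subsection{Polynomial approximation}

The next lemma is the classical argument of Kuiper and Kuo (see \cite{Ku}), in global form.

\begin{lemma}\label{l:approx}
Let $W$ be a compact nonsingular real algebraic set and $h:W\to\R$ a smooth function. Let $\Sigma$ be a finite set of isolated critical points of $h$, near each of which $h$ is a polynomial in some smooth chart.
\begin{enumerate}
\item If $\Sigma$ is the critical set of $h$, there is a polynomial function on $W$ with critical set $\Sigma$.
\item If $\Sigma$ is the set of critical points of $h$ in $h^{-1}(0)$, there is a polynomial function $g$ on $W$ for which $\Sigma$ is the set of critical points in $g^{-1}(0)$. Moreover, $h^{-1}(0)$ is carried onto $g^{-1}(0)$ by a homeomorphism of $W$ that fixes $\Sigma$ and is a diffeomorphism outside $\Sigma$.
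\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\Sigma\neq\emptyset$. Let $\rho$ be the distance to $\Sigma$. In case (1), put $K=W$. In case (2), put $K=\{|h|\le\tau\}$, with $\tau>0$ so small that $\Sigma$ is the critical set of $h$ in $K$. By \L ojasiewicz's inequality, there are $c>0$ and an integer $\alpha\ge1$ such that $\|\nabla h\|\ge c\rho^\alpha$ on $K$.

Approximate $h$ by a polynomial in the $C^{\alpha+1}$ topology. Then add a small polynomial to make the $\alpha$-jets agree on $\Sigma$. For any $\epsilon>0$, this gives a polynomial $g$ with
$$|g-h|\le\epsilon\rho^{\alpha+1},\qquad\|\nabla(g-h)\|\le\epsilon\rho^{\alpha}.$$
For small $\epsilon$, the functions $h_s=h+s(g-h)$, $s\in[0,1]$, satisfy $\|\nabla h_s\|\ge c\rho^\alpha/2$ on $K$. This proves (1).

In case (2), the zero sets of the $h_s$ lie in $\{|h|<\tau/2\}$ when $\epsilon$ is small. Take the time dependent field
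$$-(g-h)\frac{\nabla h_s}{\|\nabla h_s\|^2}$$
and multiply it by a smooth function supported in $K$ and equal to $1$ on $\{|h|\le\tau/2\}$. The result is smooth outside $\Sigma$ and has norm $O(\rho)$. Its flow is therefore complete on $W\setminus\Sigma$ and extends continuously by the identity on $\Sigma$. It carries $h^{-1}(0)$ onto $h_s^{-1}(0)$.
\end{proof}

\subsection{Consequences}

By the Nash--Tognoli theorem, every closed smooth manifold is diffeomorphic to a compact nonsingular real algebraic set.

\begin{theorem}\label{t:crit}
Let $W$ be a compact nonsingular real algebraic set of dimension $n\ge2$. The following numbers are equal:
\begin{itemize}
\item[(i)] the least number of critical points of a polynomial function on $W$;
\item[(ii)] the least number of critical points of an analytic function on $W$;
\item[(iii)] the least $k$ for which some smooth function on $W$ has all its critical points in the interiors of $k$ disjoint Milnor balls.
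\end{itemize}
\end{theorem}

\begin{proof}
Clearly (i)$\,\ge\,$(ii). Isolated analytic critical points have arbitrarily small Milnor balls, so (ii)$\,\ge\,$(iii). Given a function as in (iii), apply Lemma \ref{l:fill} in each ball, after subtracting its level. Then apply Lemma \ref{l:approx}(1). We obtain a polynomial function with $k$ critical points, so (iii)$\,\ge\,$(i).
\end{proof}

The study of the least number of critical points of a smooth function goes back to Takens \cite{T}. Sadykov and Trunov \cite[Theorem 2]{ST} proved that a cone-like critical point, say at the level $c$, has a \emph{cylindrical ball neighborhood}. This is a neighborhood that becomes a ball after rounding its corners. Its boundary consists of two pieces in the levels $c\pm\delta$ and a lateral piece made of gradient trajectories.

\begin{corollary}\label{c:cone}
If $W$ carries a smooth function with $k$ critical points, all cone-like in the sense of \cite{ST}, then it carries a polynomial function with $k$ critical points.
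\end{corollary}

\begin{proof}
Let $h$ be the function. Take cylindrical ball neighborhoods of its critical points inside disjoint open sets, and round their corners convexly. The restriction of $h$ to a lateral piece has no critical point. Near the level $c\pm\delta$, the outward conormal of the rounded boundary is a nonnegative combination of $\pm dh$ and the lateral conormal. So it is proportional to $dh$ only when it is a positive multiple of $\pm dh$. Thus we have $k$ disjoint Milnor balls, and the last step in the proof of Theorem \ref{t:crit} applies.
\end{proof}

\section{Open book structures on $S^7$ with base $S^4$}

In this section the binding is a smooth submanifold, and it may be empty. When it is empty, the open book is a fibration $S^7\to S^4$. Smooth isolated singularities in these dimensions were studied by Funar \cite{F1}. Here no asymmetric construction is needed, because every open book turns out to be symmetric.

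Let $\xi_{\ell}$ be the linear $S^3$-bundle over $S^4$ with clutching function $(u,v)\mapsto u^\ell vu^{1-\ell}$, in quaternionic notation. Let $M_\ell$ be its total space. We use the following results.
\begin{itemize}
\item The $\xi_\ell$ are the oriented linear $S^3$-bundles over $S^4$ with Euler number $1$, and $\xi_\ell$ has Pontryagin number $\pm2(2\ell-1)$ \cite{Mi2}.
\item $M_\ell$ is diffeomorphic to $S^7$ if and only if $\ell(\ell-1)\equiv0 \pmod{56}$ \cite{EK}.
\item In that case the fiberwise antipodal involution of $M_\ell$ is smoothly conjugate to the antipodal map of $S^7$ \cite[Theorem 1.1]{TZ}.
\item $\operatorname{Diff}(S^3)\simeq O(4)$, and $\operatorname{Diff}(D^3,\partial D^3)$ is contractible \cite{H}.
\end{itemize}

\begin{theorem}\label{t:85}
Every open book structure on $S^7$ with base $S^4$ is isomorphic to the one defined by $F/\|F\|$, for a homogeneous polynomial map $F:\R^8\to\R^5$ that is a submersion outside the origin. Up to diffeomorphisms of $S^7$ and $S^4$, these structures are:
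\begin{itemize}
\item[(i)] the trivial open book;
\item[(ii)] exactly one fibration $S^7\to S^4$ for each positive integer $k$ with $k^2\equiv1\pmod{224}$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose first that the binding is not empty. It has codimension $5$, so its complement is $3$-connected. The fibration has a section near the binding, so the page is $3$-connected too. A compact contractible $3$-manifold is a ball, by the Poincar\'e conjecture. By \cite{H}, the fibration is trivial relative to the boundary. The open book is therefore the one defined by a linear projection.

Suppose now that the binding is empty. The fiber is a closed simply connected $3$-manifold, hence $S^3$. By \cite{H}, the bundle is linear in a unique way. Its total space is a sphere, so its Euler number is $1$ for a suitable orientation. It is thus some $\xi_\ell$ with $\ell(\ell-1)\equiv0\pmod{56}$, and conversely all such $\ell$ occur.

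The number $k=|2\ell-1|$ is an invariant of the bundle. Conjugating both $u$ and $v$ identifies $\xi_\ell$ with $\xi_{1-\ell}$, so $k$ is a complete invariant. Since $k^2-1=4\ell(\ell-1)$, we obtain the list in (ii).

It remains to realize these fibrations, which we do as in \cite{Lo}. By \cite{TZ}, we may assume that the projection $\theta:S^7\to S^4\subset\R^5$ satisfies $\theta(-x)=\theta(x)$. Approximate $\theta$ by a polynomial map in the $C^1$ topology and take the even part. Multiplying its homogeneous components by powers of $\|x\|^2$, we get a homogeneous map $F$ of positive even degree that is $C^1$-close to $\theta$ on $S^7$.

The normalized segment from $\theta$ to $F$ consists of submersions $S^7\to S^4$. By Ehresmann's theorem, $F/\|F\|$ is isomorphic to $\theta$. By Euler's identity, the image of $dF_x$ also contains $F(x)\neq 0$. So $F$ is a submersion outside the origin.
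\end{proof}

The first values of $k$ are $1,15,97,111,113$. The value $k=1$ is the quaternionic Hopf fibration, which appears in \cite[Section 11]{Mi}.

\section{Real algebraic hypersurfaces and examples}

\paragraph{\textbf{Local setting}}
For $n\ge3$, every closed smooth hypersurface of $S^{n-1}$ bounds a region. Together with the conic structure theorem of \cite[Section 2]{Mi}, Theorem \ref{t:main} gives the following.

\begin{corollary}
For $n\ge 3$, the germs $(\R^n,f^{-1}(0))$, where $f$ is a polynomial with an isolated critical point at $0\in f^{-1}(0)$, are up to homeomorphism exactly the cones over the pairs $(S^{n-1},K)$, where $K$ is a closed smooth hypersurface, possibly empty.
\end{corollary}

\begin{example}
The simplest case of formula \eqref{eq:f} has $Z$ equal to the unit sphere of $\R^m$, one cavity and one puncture $c\in Z$:
$$f=(\|x'\|^2-x_n^2)^2-x_n\|x\|^2\|x'-x_nc\|^2+\|x\|^6 .$$
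The initial form vanishes on two antipodal spheres. The second term thickens the upper one, erases the lower one and opens a hole at $c$. The set $A_r$ is a thickened punctured sphere, that is, a ball.
\end{example}

\begin{example}
Let $T$ be a finite complex that is a subcomplex of a smooth triangulation of $S^{n-1}$, and let $A$ be a smooth regular neighborhood of $T$. Theorem \ref{t:main} gives an isolated critical point whose two pages have the homotopy types of $T$ and $S^{n-1}\setminus T$. If these differ, then by \cite[Section 3]{DACA} the function $f$ is not a component of any map to $\R^p$, $p\geq 2$, satisfying the fibration conditions of that paper.
\end{example}

\vspace{0.2cm}

\paragraph{\textbf{Global setting}}
Let $X\subset\R^n$ be closed, and put $\hat X=X\cup\{\infty\}\subset S^n$. We call $X$ a \emph{tame hypersurface} if there is a finite set $\Sigma\subset\hat X$ containing $\infty$ such that:
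\begin{itemize}
\item $\hat X\setminus\Sigma$ is a smooth hypersurface;
\item the points $b\in\Sigma$ have disjoint smooth closed ball neighborhoods $N_b$ whose boundaries are transverse to $X$;
\item each pair $(N_b,\hat X\cap N_b)$ is the cone with vertex $b$ over $(\partial N_b,X\cap\partial N_b)$, by a homeomorphism that is a diffeomorphism outside $b$.
\end{itemize}
By the conic structure theorem, applied also at infinity, the zero set of a polynomial is tame if it contains only finitely many critical points. The converse holds up to homeomorphism.

\begin{theorem}\label{t:global}
Let $X\subset\R^n$, $n\ge3$, be a tame hypersurface. There are a polynomial $g$ and a homeomorphism $\Phi$ of $\R^n$ with $\Phi(X)=g^{-1}(0)$, such that $\Phi$ is a diffeomorphism outside $\Sigma$ and $g$ has no critical point in $\Phi(X\setminus\Sigma)$.

In particular, if $\Sigma=\{\infty\}$, a diffeomorphism of $\R^n$ carries $X$ onto a nonsingular algebraic hypersurface.
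\end{theorem}

\begin{proof}
The manifold $S^n\setminus\bigcup\Int N_b$ is simply connected. So the part of $X$ that it contains is the regular zero set of a smooth function $h$, which we may take to be defined on a neighborhood of that manifold. Extend $h$ over each ball $N_b$, with center $b$, by the first part of Lemma \ref{l:fill}. Call the result $h'$.

By Lemma \ref{l:fill}(3), there is a vector field on $N_b\setminus\{b\}$ that is tangent to $h'^{-1}(0)$ and points outwards along the concentric spheres. Near $\partial N_b$ we may take it to be the field of the given cone structure. After rescaling it near $b$, its trajectories present $(N_b,h'^{-1}(0)\cap N_b)$ as a cone with the same base.

Comparing the two cone structures gives a homeomorphism of $S^n$ that carries $\hat X$ onto $h'^{-1}(0)$, fixes $\Sigma$ and is a diffeomorphism outside $\Sigma$. Now apply Lemma \ref{l:approx}(2) to $h'$, with $W=S^n\subset\R^{n+1}$. Finally, project stereographically from $\infty$. A polynomial function on $S^n$ becomes a polynomial on $\R^n$ divided by a power of $1+\|y\|^2$, and we let $g$ be the numerator.
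\end{proof}

\begin{example}
Let $Y$ be a compact smooth hypersurface of the closed ball $D^n$, $n\ge 3$, that meets $\partial D^n$ transversally in $\partial Y$. Then $(\Int D^n,\Int Y)$ is diffeomorphic to $(\R^n,g^{-1}(0))$ for a polynomial $g$ having $0$ as a regular value. Thus the link at infinity and the embedded hypersurface that it bounds can both be prescribed.
\end{example}

\begin{thebibliography}{DACA}

\bibitem[AK1]{AK1} S. Akbulut and H. King, \emph{All knots are algebraic}, Comment. Math. Helv. 56 (1981), 339--351.

\bibitem[AK2]{AK2} S. Akbulut and H. King, \emph{The topology of real algebraic sets with isolated singularities}, Ann. of Math. 113 (1981), 425--446.

\bibitem[AHSS]{AHSS} R. Ara\'ujo dos Santos, M. A. B. Hohlenwerger, O. Saeki and T. O. Souza, \emph{New examples of Neuwirth--Stallings pairs and non-trivial real Milnor fibrations}, Ann. Inst. Fourier 66 (2016), 83--104.

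\bibitem[BS]{BS} R. Benedetti and M. Shiota, \emph{On real algebraic links on $S^3$}, Boll. Unione Mat. Ital. (8) 1B (1998), 585--609.

\bibitem[Bo]{Bo} B. Bode, \emph{Closures of T-homogeneous braids are real algebraic}, Algebr. Geom. Topol. 25 (2025).

\bibitem[CL]{CL} P. T. Church and K. Lamotke, \emph{Non-trivial polynomial isolated singularities}, Indag. Math. 37 (1975), 149--154.

\bibitem[DACA]{DACA} N. Dutertre, R. Ara\'ujo dos Santos, Y. Chen and A. Andrade, \emph{Open book structures on semi-algebraic manifolds}, arXiv preprint, 2014.

\bibitem[EK]{EK} J. Eells and N. Kuiper, \emph{An invariant for certain smooth manifolds}, Ann. Mat. Pura Appl. 60 (1962), 93--110.

\bibitem[F1]{F1} L. Funar, \emph{Global classification of isolated singularities in dimensions $(4,3)$ and $(8,5)$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 10 (2011), 819--861.

\bibitem[F2]{F2} L. Funar, \emph{Maps with finitely many critical points into high dimensional manifolds}, arXiv:1906.00718.

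\bibitem[H]{H} A. Hatcher, \emph{A proof of the Smale conjecture, $\operatorname{Diff}(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983), 553--607.

\bibitem[K]{K} H. King, \emph{Topological type of isolated critical points}, Ann. of Math. 107 (1978), 385--397.

\bibitem[Ku]{Ku} T.-C. Kuo, \emph{On $C^0$-sufficiency of jets of potential functions}, Topology 8 (1969), 167--171.

\bibitem[Lo]{Lo} E. Looijenga, \emph{A note on polynomial isolated singularities}, Indag. Math. 33 (1971), 418--421.

\bibitem[Mi]{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, Princeton Univ. Press, 1968.

\bibitem[Mi2]{Mi2} J. Milnor, \emph{On manifolds homeomorphic to the $7$-sphere}, Ann. of Math. 64 (1956), 399--405.

\bibitem[Pe]{Pe} B. Perron, \emph{Le n\oe ud ``huit'' est alg\'ebrique r\'eel}, Invent. Math. 65 (1982), 441--451.

\bibitem[ST]{ST} R. Sadykov and S. Trunov, \emph{Isolated singularities of hypersurfaces}, arXiv:2207.10072.

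\bibitem[Se]{Se} H. Seifert, \emph{Algebraische Approximation von Mannigfaltigkeiten}, Math. Z. 41 (1936), 1--17.

\bibitem[T]{T} F. Takens, \emph{The minimal number of critical points of a function on a compact manifold and the Lusternik--Schnirelman category}, Invent. Math. 6 (1968), 197--244.

\bibitem[TZ]{TZ} Z. Tang and W. Zhang, \emph{$\eta$-invariant and a problem of B\'erard-Bergery on the existence of closed geodesics}, Adv. Math. 254 (2014), 41--48.

\end{thebibliography}

\end{document}
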